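\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathfrak H}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Theta series and the stable range for moduli spaces\\ of curves with level structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
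\maketitle

\begin{abstract}
The mapping class group of genus $g$ and its level-$\ell$ subgroup have the same rational cohomology in degrees at most $g-2$. We prove that this range is optimal to within one degree: the two differ in degree $g$ whenever $g\ge2$, $\ell\ge5$, and $-1$ is not a square modulo $\ell$. For a surface with one puncture they differ in every degree from $g$ to $3g-2$. In these degrees the Betti numbers are at least a constant times $\ell^{2g}$ along arithmetic progressions of levels. This determines the optimal slope in Putman's stability theorem.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\Sigma_{g,n}^b$ be an oriented surface of genus $g\ge2$ with $n$ punctures and $b$ boundary components, and let $\Mod_{g,n}^b$ be its pure mapping class group. We omit indices that are zero. The level-$\ell$ subgroup is
\[\Mod_{g,n}^b(\ell):=\ker\big[\Mod_{g,n}^b\to\Aut H_1(\Sigma_{g,n}^b;\Z/\ell\Z)\big].\]
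Its rational cohomology is that of a moduli space of curves with level structure. By transfer, the restriction map
\begin{equation}\label{eqn:res}
H^k(\Mod_{g,n}^b;\Q)\longrightarrow H^k(\Mod_{g,n}^b(\ell);\Q)
\end{equation}
is injective, and its image consists of the classes fixed by the deck group.

\begin{prob}\label{prob:range}
Determine the optimal range of degrees $k$ in which (\ref{eqn:res}) is an isomorphism for all $\ell$.
\end{prob}

In large genus, (\ref{eqn:res}) was shown to be an isomorphism for $k=1$ by Hain \cite{hain} and for $k=2$ by Putman \cite{putman2}. Putman \cite{putman} later proved this whenever $g\ge 2k^2+7k+2$, and remarked that his range could probably be improved. For $n+b\le1$, Gaifullin's recent theorems on the Torelli group \cite{gaifullin} improve it to $k\le g-2$; see Proposition \ref{prop:stable}.

The known unstable families lie far above this range. Fullarton--Putman \cite{FP} found many level-dependent classes for a closed surface in the top degree $4g-5$, and Brendle--Broaddus--Putman \cite{BBP} did the same in the top degree for surfaces with punctures and boundary.

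We show that level-dependent classes appear already in degree $g$. Call $\ell$ \emph{admissible} if $\ell\ge5$ and $-1$ is not a square modulo $\ell$. The second condition says that $\ell$ is divisible by $4$ or by a prime congruent to $3$ modulo $4$, so the admissible integers have density one.

\begin{mainthm}\label{thm:sharp}
Fix $g\ge2$, $n,b\ge0$, and an admissible $\ell$. The map (\ref{eqn:res}) is not surjective for $k=g$. Consequently, if $n+b\le1$, then the first degree in which (\ref{eqn:res}) is not an isomorphism is $g-1$ or $g$.
\end{mainthm}

\begin{mainthm}\label{thm:degrees}
Fix $g\ge2$ and an admissible $\ell$, and take $b=0$. The map (\ref{eqn:res}) is not surjective in each of the following cases:
\begin{enumerate}
\item[(i)] $n=0$ and $k=g,\,g+2,\ldots,3g-4$;
\item[(ii)] $n=1$ and $g\le k\le 3g-2$.
\end{enumerate}
\end{mainthm}

\begin{mainthm}\label{thm:growth}
Fix $g\ge2$, and let $d$ be $4$ or a prime congruent to $3$ modulo $4$. There is a constant $C>0$ such that
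\[\dim H^k(\Mod_{g,n}(\ell);\Q)\ge C\cdot\ell^{2g}\]
for every multiple $\ell\ge5$ of $d$ and every pair $(n,k)$ in Theorem \ref{thm:degrees}.
\end{mainthm}

For $n+b\le1$, Theorem \ref{thm:sharp} shows that the optimal range in Problem \ref{prob:range} has slope exactly $1$. For one puncture, Theorem \ref{thm:degrees} and Proposition \ref{prop:stable} decide whether (\ref{eqn:res}) is an isomorphism for all $\ell$ in every degree up to the middle dimension $3g-2$, except for $k=g-1$.

\begin{rmk}
We do not settle the degree $k=g-1$. For $g=2$ there are level-dependent classes in this degree, by McCarthy \cite{mccarthy}. For $g=3$, the second homology of the Torelli group is finitely generated \cite{gaifullin3}, so the spectral sequence in Proposition \ref{prop:stable} bounds the second Betti number of $\Mod_3(\ell)$ independently of $\ell$. By Theorem \ref{thm:growth}, the first unbounded Betti number in genus $3$ is therefore the third. We make no claim about levels that are not admissible.
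\end{rmk}

\paragraph{About the proofs.}
Our classes have the form $[\omega]\lambda_1^j$ with $0\le j\le g-2$. Here $\lambda_i$ is the $i$-th Chern class of the Hodge bundle, and $\omega$ is a holomorphic form built from the theta series of an imaginary quadratic field. Constructing holomorphic forms from theta series is classical; see Freitag \cite{freitag}, Anderson \cite{anderson}, and Weissauer \cite{weissauer}. The main task is to show that the products remain nonzero on the open moduli space of curves.

For this we adapt Faber's use of the class $\lambda_g\lambda_{g-1}$, which detects tautological classes because it vanishes on the Deligne--Mumford boundary \cite{faber}. We show that $[\bar\omega]\lambda_{g-1}$ also vanishes on each boundary divisor. We then show that the resulting intersection number is nonzero, by pointwise positivity of Chern forms. (Such positivity was used for $\lambda_g$ by Keel--Sadun \cite{KS}.) To count independent classes, we use the sparse pairing argument that Xue \cite{xue} and Studenmund--Tshishiku \cite{ST} apply to geometric cycles in congruence covers, with Fourier coefficients in the role of the dual cycles.

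\paragraph{Outline.}
Section \ref{sec:tools} collects the general tools. We construct the forms in \S\ref{sec:theta}, study their products with Chern forms in \S\ref{sec:chern}, and prove nonvanishing in cohomology in \S\ref{sec:cohomology}. Theorems \ref{thm:sharp}--\ref{thm:growth} are deduced in \S\ref{sec:counting}.

\section{Detecting and counting classes on open varieties}\label{sec:tools}

We detect a class on an open variety by pairing it with a class that dies on each boundary divisor.

\begin{prop}\label{prop:detect}
Let $X$ be a smooth projective variety, and let $U\subset X$ be the complement of a simple normal crossings divisor with components $D_i$. Suppose $a,a'\in H^*(X;\C)$ are homogeneous, $a'|_{D_i}=0$ for every $i$, and $\int_X aa'\ne0$. Then $a|_U\ne0$.
\end{prop}

\begin{proof}
If $a|_U=0$, then $a$ is a sum of Gysin images of classes $a_i\in H^*(D_i;\C)$, by Deligne \cite[Cor.\ 8.2.8]{hodge3}. The projection formula then gives $\int_Xaa'=\sum_i\int_{D_i}a_i\,a'|_{D_i}=0$.
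\end{proof}

We compute with the Hodge metric, which is singular at the boundary. This is justified by the following theorem; see \cite[Thms.\ 1.4 and 3.1]{mumford}, \cite[Cor.\ 5.23]{CKS}, and \cite[\S5]{kollar}.

\begin{thm}[Mumford, Cattani--Kaplan--Schmid, Koll\'ar]\label{thm:currents}
Let $Y$ be a smooth projective variety, and let $E$ be a direct sum of Hodge bundles of families of stable pointed curves over $Y$. Assume that the families are smooth over the complement $Y^\circ$ of a simple normal crossings divisor. Then every polynomial in the Chern forms of the Hodge metric on $E|_{Y^\circ}$ is locally integrable on $Y$. It defines a closed current that represents the same polynomial in the Chern classes of $E$.
\end{thm}

For counting we use the following lemma; see \cite[Lem.\ 6]{xue} and \cite[Lem.\ 2.2]{ST}.

\begin{lem}[Xue]\label{lem:xue}
Suppose an $N\times N$ matrix has nonzero diagonal entries and at most $t$ nonzero entries in each row. Then its rank is at least $N/t$.
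\end{lem}

\begin{proof}
Choose rows that form a basis of the row space. No column is zero, so the supports of these rows cover all $N$ columns.
\end{proof}

\section{Explicit construction of holomorphic forms}\label{sec:theta}

Fix an admissible $\ell$ and write $\ell=dm$, where $d$ is $4$ or a prime congruent to $3$ modulo $4$. The field $K=\Q(\sqrt{-d})$ has discriminant $-d$. Let $\OO\subset\C$ be its ring of integers, and set
\[L=m\sqrt{-d}\;\OO,\qquad R=\tfrac12m\sqrt d.\]
The different of $K$ is $\sqrt{-d}\,\OO$, and $m^2d\ge\ell\ge5$. This gives the following two facts.
\begin{enumerate}
\item[(L1)] The lattices $L$ and $\OO$ are dual under the pairing $(x\bar y+\bar xy)/\ell$, and $|y|^2\in\ell\Z$ for all $y\in L$.
\item[(L2)] We have $R>1$, and distinct elements of $\OO$ of absolute value less than $R$ are distinct modulo $L$.
\end{enumerate}

\subsection{Theta series}

Let $\HH_g$ be the Siegel upper half space, let $\Gamma(\ell)<\Sp_{2g}(\Z)$ be the principal congruence subgroup, and write $e(s)=\exp(2\pi is)$. For $r\ge0$ and a column vector $\mu\in\OO^g$, define a holomorphic function $F_\mu:\HH_g\to\Sym^r\C^g$ by
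\[F_\mu(\tau)=\sum_{x\in\mu+L^g}x^r\;e\big(\bar x^t\tau x/\ell\big).\]
Let $\Theta_r$ be the span of the $F_\mu$, which is finite dimensional. For $\gamma=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in\Sp_{2g}(\Z)$, put $M=C\tau+D$ and
\[(F|\gamma)(\tau)=\det(M)^{-1}\,\Sym^r(M^{-1})\,F(\gamma\tau).\]
The next lemma is standard. We include a proof because we need the exact level.

\begin{lem}\label{lem:modular}
The space $\Theta_r$ is stable under $\Sp_{2g}(\Z)$, and $\Gamma(\ell)$ acts trivially on it. For every symmetric integer matrix $B$,
\begin{equation}\label{eqn:character}
F_\mu(\tau+B)=e\big(\bar\mu^tB\mu/\ell\big)\,F_\mu(\tau).
\end{equation}
\end{lem}

\begin{proof}
For $x\in\OO^g$ the number $\bar x^tBx$ is an integer. By (L1), its class modulo $\ell$ depends only on $x$ modulo $L^g$. This proves (\ref{eqn:character}).

Fix $u\in\C^g$. With respect to the pairing in (L1), the Gaussian $x\mapsto e\big((\bar x^t\tau x+u^tx)/\ell\big)$ on $\C^g$ has Fourier transform
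\[y\longmapsto c\,\det(\tau)^{-1}\,e\big(-(\bar y+u)^t\tau^{-1}y/\ell\big),\]
where $c$ is a constant. Apply Poisson summation over $\mu+L^g$ and compare the terms of degree $r$ in $u$. This gives constants $c_{\mu\nu}$ with
\[F_\mu(\tau)=\sum_{\nu\in(\OO/L)^g}c_{\mu\nu}\,\det(\tau)^{-1}\,\Sym^r(\tau^{-1})\,F_\nu(-\tau^{-1}).\]
Thus $\Theta_r$ is contained in its image under the inversion, and so equals it. The inversion and the translations generate $\Sp_{2g}(\Z)$, so $\Theta_r$ is stable.

By (\ref{eqn:character}), the translations $\tau\mapsto\tau+\ell B$ act trivially. Since $g\ge2$, their normal closure is $\Gamma(\ell)$, by Mennicke \cite{mennicke}.
\end{proof}

\subsection{Forms on the moduli space}

Let $(\tau,\zeta)$ be the coordinates on $\HH_g\times\C^g$. For $x\in\C^g$, define
\[\alpha_0(x)=(d\tau\,x)_1\wedge\cdots\wedge(d\tau\,x)_g,\qquad\alpha_1(x)=(x^td\zeta)\wedge\alpha_0(x).\]
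Since $d\tau$ is symmetric, we have $x^td\tau\,v=v^td\tau\,x$, and so
\begin{equation}\label{eqn:kill}
(x^td\tau\,v)\wedge\alpha_0(x)=0\qquad\text{for all }v\in\C^g.
\end{equation}
For $n\in\{0,1\}$, the form $\alpha_n(x)$ is a homogeneous polynomial of degree $g+n$ in $x$. It therefore defines a linear map on $\Sym^{g+n}\C^g$, which we also call $\alpha_n$. For $F\in\Theta_{g+n}$, define the holomorphic $(g+n)$-form
\[\omega_F=\alpha_n(F(\tau)).\]

\begin{lem}\label{lem:invariant}
The form $\omega_F$ is invariant under $\zeta\mapsto\zeta+\tau v+v'$ for all $v,v'\in\R^g$. For $\gamma\in\Sp_{2g}(\Z)$ acting by $(\tau,\zeta)\mapsto(\gamma\tau,(M^t)^{-1}\zeta)$, we have $\gamma^*\omega_F=\omega_{F|\gamma}$.
\end{lem}

\begin{proof}
The first statement follows from (\ref{eqn:kill}). For the second, put $y=M^{-1}x$. From $d(\gamma\tau)=(M^t)^{-1}d\tau\,M^{-1}$ we get $\gamma^*\alpha_0(x)=\det(M)^{-1}\alpha_0(y)$. Also
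\[\gamma^*(x^td\zeta)=y^td\zeta-y^td\tau\,C^t(M^t)^{-1}\zeta.\]
The last term has zero wedge product with $\alpha_0(y)$, by (\ref{eqn:kill}). Hence $\gamma^*\alpha_n(x)=\det(M)^{-1}\alpha_n(y)$ for $n=0,1$, and the lemma follows by linearity.
\end{proof}

For $n\in\{0,1\}$, let $U_n$ be the quotient of Teichm\"uller space by $\Mod_{g,n}(\ell)$. It is a smooth quasi-projective variety of dimension $3g-3+n$ and a classifying space for $\Mod_{g,n}(\ell)$. Locally on $U_n$, let $\tau$ be the period matrix. When $n=1$, let $\zeta$ be the Abel--Jacobi image of $(2g-2)q-K_C$, where $q$ is the marked point of the curve $C$. By Lemmas \ref{lem:modular} and \ref{lem:invariant}, $\omega_F$ pulls back to a well-defined holomorphic form on $U_n$, which we again call $\omega_F$. The map $F\mapsto\omega_F$ is equivariant for the deck group $\Sp_{2g}(\Z/\ell\Z)$.

\section{Products with Chern forms}\label{sec:chern}

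Let $c_k$ be the $k$-th Chern form of the Hodge metric on $\HH_g$. In this section we show that $\omega_F\wedge c_{g-1}$ vanishes along products of Siegel spaces, but not along the Jacobian locus.

\subsection{A formula for the Chern forms}

Fix a point of $\HH_g$. At this point, put $S=(\im\tau)^{-1/2}$ and $\theta=S\,d\tau\,S$. For $z\in\C^g$ and $I\subset\{1,\ldots,g\}$, set
\[\beta_I(z)=\bigwedge_{j\in I}(\theta z)_j.\]
For fixed $z$, the forms $\beta_I(z)$ with $|I|=k$ have the same span as the forms
\begin{equation}\label{eqn:span}
(v_1^t\,d\tau\,Sz)\wedge\cdots\wedge(v_k^t\,d\tau\,Sz),\qquad v_1,\ldots,v_k\in\C^g.
\end{equation}

\begin{lem}\label{lem:chern}
Let $\mathbb E$ denote the average over a standard complex Gaussian vector $z\in\C^g$. At the given point,
\[c_k=(8\pi)^{-k}\sum_{|I|=k}\mathbb E\Big[\,i^{k^2}\beta_I(z)\wedge\overline{\beta_I(z)}\,\Big].\]
\end{lem}

\begin{proof}
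In the frame of normalized differentials, the Hodge metric is a constant multiple of $Y=\im\tau$. Its curvature is
\[\bar\partial(Y^{-1}\partial Y)=-\tfrac14\,Y^{-1}d\bar\tau\,Y^{-1}\wedge d\tau.\]
This matrix is conjugate to the transpose of $\frac14(\rho_{ab})$, where $\rho_{ab}=\sum_s\theta_{as}\wedge\bar\theta_{bs}$. Hence
\[c_k=\Big(\frac{i}{8\pi}\Big)^k\sum_{|I|=k}\det(\rho_{ab})_{a,b\in I}.\]
Wick's formula for Gaussian moments gives
\[\mathbb E\prod_{a\in I}\Big((\theta z)_a\wedge\overline{(\theta z)_a}\Big)=\sum_{\sigma}\sgn(\sigma)\prod_{a\in I}\rho_{a\sigma(a)}.\]
Here $\sigma$ runs over the permutations of $I$, and the sign comes from reordering the antiholomorphic $1$-forms. Finally, $i^k$ times the product on the left is $i^{k^2}\beta_I(z)\wedge\overline{\beta_I(z)}$.
\end{proof}

\subsection{Vanishing}

\begin{lem}\label{lem:vanish}
For $g\ge1$ and $x\in\C^g$, the following hold.
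\begin{enumerate}
\item[(i)] $\alpha_0(x)\wedge c_g=0$ on $\HH_g$.
\item[(ii)] $\alpha_0(x)\wedge c_{g-1}$ restricts to zero on $\HH_h\times\HH_{g-h}$ for $0<h<g$.
\end{enumerate}
\end{lem}

\begin{proof}
For $|I|=g$, the form $\beta_I(z)$ is a multiple of $\alpha_0(Sz)$. If $x$ and $z$ are nonzero, then $x^td\tau\,Sz$ is a nonzero $1$-form that divides both $\alpha_0(x)$ and $\alpha_0(Sz)$. So $\alpha_0(x)\wedge\beta_I(z)=0$ for all $x$ and $z$, and (i) follows from Lemma \ref{lem:chern}.

On $\HH_h\times\HH_{g-h}$, mark the two factors with primes. Then
\[\alpha_0(x)=\alpha_0'(x')\wedge\alpha_0''(x''),\qquad c_{g-1}=c_h'\wedge c_{g-h-1}''+c_{h-1}'\wedge c_{g-h}''.\]
Now (ii) follows by applying (i) to each factor.
\end{proof}

\subsection{Positivity}

Let $J\subset\HH_g$ be the set of period matrices of smooth curves.

\begin{prop}\label{prop:positive}
Fix $n\in\{0,1\}$, and assume that $F\in\Theta_{g+n}$ does not vanish identically on $J$. Then the top-degree form
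\[\Omega=i^{(g+n)^2}\,\omega_F\wedge\bar\omega_F\wedge c_{g-1}\wedge c_1^{g-2}\]
is nonnegative on $U_n$ and positive at some point.
\end{prop}

\begin{proof}
Put $p=2g-1+n$. By Lemma \ref{lem:chern}, at each point $\Omega$ is a positive multiple of
\[\sum_{|I|=g-1}\mathbb E\big[\,i^{p^2}\eta_{I,z}\wedge\bar\eta_{I,z}\wedge c_1^{g-2}\,\big],\qquad\text{where }\eta_{I,z}=\omega_F\wedge\beta_I(z).\]
Each $\eta_{I,z}$ has type $(p,0)$ and $c_1$ is semipositive, so every integrand is nonnegative. The integrands are continuous in $z$, so it suffices to find a point and a pair $(I,z)$ for which one is positive.

The period map is an immersion on a dense open subset of Teichm\"uller space, and $c_1$ is positive definite there. Choose a curve $C$ in this subset with $F(\tau)\ne0$. Use the normalized differentials $w_1,\ldots,w_g$ to identify $\C^g$ with $H^0(C,K_C)$. The cotangent space of Teichm\"uller space at $C$ is $H^0(C,K_C^2)$. By Rauch's variational formula, we can scale this identification so that $v^td\tau\,x$ is the product $vx$.

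\medskip\noindent{\it Claim.} For every nonzero $G\in\Sym^g\C^g$, there is a pair $(I,z)$ with $|I|=g-1$ such that $\alpha_0(G)\wedge\beta_I(z)\ne0$ in $\bigwedge^{2g-1}H^0(C,K_C^2)$.

\medskip\noindent{\it Proof of Claim.}
Evaluation at a point $q\in C$, in a local coordinate, is a tangent vector $\epsilon_q\in H^0(C,K_C^2)^*$. For points $q_1,\ldots,q_g$, we have
\[\alpha_0(x)(\epsilon_{q_1},\ldots,\epsilon_{q_g})=x(q_1)\cdots x(q_g)\,\det\big(w_a(q_b)\big).\]
Regard $G$ as a nonzero section of $K_C^{\boxtimes g}$ on $C^g$. By linearity,
\[\alpha_0(G)(\epsilon_{q_1},\ldots,\epsilon_{q_g})=G(q_1,\ldots,q_g)\,\det\big(w_a(q_b)\big).\]
Neither factor vanishes identically on $C^g$, so we can choose the points so that this number $\delta$ is nonzero.

Let $v_0$ be a nonzero differential that vanishes at $q_1,\ldots,q_{g-1}$. Let $v_1,\ldots,v_{g-1}$ be a basis for the differentials that vanish at $q_g$. The products $v_1v_0,\ldots,v_{g-1}v_0$ are linearly independent, and each vanishes at all of $q_1,\ldots,q_g$. Let $\beta\ne0$ be their wedge product. Contracting $\alpha_0(G)\wedge\beta$ with $\epsilon_{q_1},\ldots,\epsilon_{q_g}$ gives $\pm\delta\beta\ne0$. By (\ref{eqn:span}), $\beta$ is a linear combination of the forms $\beta_I(S^{-1}v_0)$. This proves the claim.

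\medskip
If $n=0$, apply the claim to $G=F(\tau)$. Then $\eta_{I,z}\ne0$, and the integrand is positive because $c_1$ is positive definite.

If $n=1$, regard $F(\tau)$ as a section on $C^{g+1}$. Choose the marked point $q$ so that $G=F(\tau)(q,\,\cdot\,)$ is nonzero, and take $(I,z)$ from the claim. Let $s$ be a local fiber coordinate for $U_1\to U_0$ at $q$. On the vertical vector $\partial/\partial s$, the form $d\tau$ vanishes and $x^td\zeta$ takes the value $(2g-2)x(q)$. Hence
\[\eta_{I,z}=(2g-2)\,ds\wedge\alpha_0(G)\wedge\beta_I(z)+\eta',\]
where $\eta'$ involves only cotangent vectors of $U_0$. Since $c_1$ is pulled back from $U_0$, only the first term contributes to the integrand, and its contribution is positive.
\end{proof}

\section{Theta series in cohomology}\label{sec:cohomology}

Fix $n\in\{0,1\}$. Since $\ell\ge3$, the universal curve over $U_0$ extends to a family of stable curves over a projective compactification \cite[\S3]{gabber}. The total space of this family compactifies $U_1$ and maps to the stack $\overline{\mathcal M}_{g,1}$. Resolving singularities, we obtain a smooth projective variety $X\supset U_n$ with simple normal crossings boundary, together with a family of stable $n$-pointed curves whose smooth fibers are those over $U_n$. Let $E$ be the Hodge bundle on $X$, and set $\lambda_k=c_k(E)\in H^{2k}(X;\Q)$.

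\subsection{Behavior at the boundary}

\begin{prop}\label{prop:boundary}
For every $F\in\Theta_{g+n}$, the form $\omega_F$ extends holomorphically to $X$. The class $[\omega_F]\lambda_{g-1}$ restricts to zero on every component $D$ of $X\setminus U_n$.
\end{prop}

\begin{proof}
Let $r$ be the first Betti number of the dual graph of a general fiber over $D$.

\paragraph{Local coordinates.}
Near a general point of $D$, let $t$ be a local equation for $D$. Choose a symplectic basis for the homology of the nearby smooth fibers whose first $r$ $a$-cycles span the lattice of vanishing cycles. By Lemmas \ref{lem:modular} and \ref{lem:invariant}, changing the basis only replaces $F$ by another element of $\Theta_{g+n}$. In this basis the period matrix has the standard expansion
\[\tau=\frac{\log t}{2\pi i}\begin{pmatrix}N&0\\0&0\end{pmatrix}+\tau_0.\]
Here $N$ is a positive definite $r\times r$ integer matrix, and $\tau_0$ is holomorphic across $D$. Along $D$, the lower right block $\tau'$ of $\tau_0$ is the period matrix of the normalized fiber. The monodromy lies in $\Gamma(\ell)$, so $N$ is divisible by $\ell$. After rescaling $t$ and shrinking the neighborhood, we may assume that $|t|<1$ and that $\im\tau_0$ is uniformly positive definite.

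When $n=1$ we also need to control $\zeta$. The N\'eron model at the generic point of $D$ has finite component group. Hence some multiple of the Abel--Jacobi section extends across a general point of $D$ as a section of the generalized Jacobian. This means that $\zeta=\zeta_0+\tau v+v'$, with $\zeta_0$ holomorphic across $D$ and $v,v'\in\Q^g$. By Lemma \ref{lem:invariant}, we may replace $\zeta$ by $\zeta_0$.

\paragraph{Extension of $\omega_F$.}
Write $x=(y,x')\in\OO^r\times\OO^{g-r}$. The form $\omega_F$ is a sum, with bounded coefficients, of the terms
\[t^{\nu(x)}\,e\big(\bar x^t\tau_0x/\ell\big)\,\alpha_n(x),\qquad\nu(x)=\bar y^tNy/\ell.\]
If $y\ne0$, then $\nu(x)$ is a positive integer and $\alpha_n(x)=\xi+\frac{dt}{t}\wedge\xi'$ with $\xi,\xi'$ holomorphic. Such a term is holomorphic and restricts to zero as a form on $D$. If $y=0$, then $\nu(x)=0$ and $\alpha_n(x)$ is holomorphic. In this case $\alpha_n(x)$ is divisible by
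\[\alpha_0'(x')=(d\tau'x')_1\wedge\cdots\wedge(d\tau'x')_{g-r}.\]
The series converges normally, because $\im\tau_0$ is uniformly positive definite. So $\omega_F$ extends across a general point of each boundary component, and then to all of $X$ by Hartogs' theorem. Moreover, near a general point of $D$ there are holomorphic forms $\xi_{x'}$ such that
\begin{equation}\label{eqn:restriction}
\omega_F|_D=\sum_{x'\in\OO^{g-r}}\xi_{x'}\wedge\alpha_0'(x').
\end{equation}

\paragraph{The product with $\lambda_{g-1}$.}
Choose a smooth projective variety $Y$ and a generically finite surjection $Y\to D$ over which the components of the generic fiber and the branches at its nodes are labeled. The family over $Y$ is then glued from families of stable pointed curves. After blowing up, these are smooth outside a simple normal crossings divisor. Let $E'$ be the sum of their Hodge bundles, which has rank $g-r$. Taking residues at the nodes gives an exact sequence
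\[0\to E'\to E|_Y\to\mathcal O_Y^{\oplus r}\to0,\]
so $\lambda_{g-1}|_Y=c_{g-1}(E')$. The map $H^*(D;\C)\to H^*(Y;\C)$ is injective. By Theorem \ref{thm:currents}, it therefore suffices to show that the wedge product of $\omega_F|_Y$ with the $(g-1)$-st Chern form of $E'$ vanishes on a dense open set. There are three cases.

If $r\ge2$, then $E'$ has rank less than $g-1$, and the Chern form is zero.

If $r=1$, then the Chern form is the pullback under $\tau'$ of the top Chern form on $\HH_{g-1}$. The product vanishes by (\ref{eqn:restriction}) and Lemma \ref{lem:vanish}(i).

If $r=0$, then the dual graph is a tree with at least two leaves. Since $n\le1$, stability forces each leaf to have positive genus. In a symplectic basis adapted to a leaf, the period map along $D$ takes values in $\HH_h\times\HH_{g-h}$ with $0<h<g$. The product vanishes by (\ref{eqn:restriction}) and Lemma \ref{lem:vanish}(ii).
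\end{proof}

\subsection{Nonvanishing on the open moduli space}

\begin{thm}\label{thm:nonzero}
Fix $n\in\{0,1\}$ and $0\le j\le g-2$. If $F\in\Theta_{g+n}$ does not vanish identically on $J$, then
\[[\omega_F]\,\lambda_1^j\ne0\quad\text{in }H^{g+n+2j}(U_n;\C).\]
\end{thm}

\begin{proof}
On $X$, consider the classes
\[a=[\omega_F]\,\lambda_1^j\qquad\text{and}\qquad a'=[\bar\omega_F]\,\lambda_{g-1}\,\lambda_1^{g-2-j}.\]
By Proposition \ref{prop:boundary} and complex conjugation, $a'$ restricts to zero on every boundary component. The form $\omega_F\wedge\bar\omega_F$ is smooth and closed on $X$, so Theorem \ref{thm:currents} gives
\[i^{(g+n)^2}\int_Xaa'=\int_{U_n}\Omega.\]
The right side is positive by Proposition \ref{prop:positive}. Now apply Proposition \ref{prop:detect}.
\end{proof}

\begin{rmk}
The bound $j\le g-2$ cannot be improved, since $\lambda_1^{g-1}=0$ on $\mathcal M_g$ by Looijenga \cite{looijenga}.
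\end{rmk}

\section{Counting unstable classes}\label{sec:counting}

It remains to find many theta series that are independent on $J$, and to check that the deck group moves the resulting classes.

\subsection{Theta series on the Jacobian locus}

Partition $\{1,\ldots,g\}$ into blocks of size $2$ or $3$, and let $Z\subset\HH_g$ be the corresponding set of block diagonal matrices. Period matrices are dense in $\HH_2$ and $\HH_3$, and a chain of smooth curves can be smoothed. Hence $Z$ lies in the closure of $J$.

Let $P$ be the set of $\mu\in\OO^g$ such that $|\mu_a|<R$ for every $a$, and such that the entries in each block generate the unit ideal of $\OO$. By (L2), $P$ contains $(1,\ldots,1)$. For $s\ge2$, the $s$-tuples that generate the unit ideal have density $1/\zeta_K(s)>0$ in $\OO^s$. Since $R=\ell/(2\sqrt d)$, there is a constant $C_0=C_0(g,d)>0$ such that
\begin{equation}\label{eqn:size}
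|P|\ge C_0\cdot\ell^{2g}.
\end{equation}

\begin{prop}\label{prop:count}
Fix $r\ge0$. For $\mu\in P$, the function $F_\mu\in\Theta_r$ does not vanish identically on $J$. The restrictions of these functions to $J$ span a space of dimension at least $12^{-g}|P|$.
\end{prop}

\begin{proof}
By continuity, it suffices to prove both statements with $Z$ in place of $J$. For $x\in\OO^g$, let $T(x)$ be the block diagonal part of the Gram matrix $\big(\re(\bar x_ax_b)\big)$. For $\tau\in Z$ we have $\bar x^t\tau x=\tr(T(x)\tau)$.

For $\nu\in P$, define a functional $\phi_\nu$ on $\Theta_r|_Z$ as follows. Take the Fourier coefficient of $e\big(\tr(T(\nu)\tau)/\ell\big)$, and apply the linear form on $\Sym^r\C^g$ given by $x^r\mapsto(\bar\nu^tx)^r$. Then
\[\phi_\nu(F_\mu)=\sum_{x\in\mu+L^g,\ T(x)=T(\nu)}(\bar\nu^tx)^r.\]
Any $x$ in this sum satisfies $|x_a|=|\nu_a|<R$ for all $a$, so $x=\mu$ by (L2). Hence $\phi_\mu(F_\mu)=(\bar\mu^t\mu)^r\ne0$, and $\phi_\nu(F_\mu)=0$ unless $T(\nu)=T(\mu)$.

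Fix $\mu$ and suppose that $T(\nu)=T(\mu)$. In each block, the entries of $\mu$ and $\nu$ are vectors in the Euclidean plane with the same Gram matrix. So on this block $\nu=u\mu$ or $\nu=u\bar\mu$, for some $u\in\C$ with $|u|=1$. The entries of $\mu$ in the block generate the unit ideal, so $u\in\OO$. There are at most six such $u$, and hence at most $12$ choices for each block of $\nu$.

The matrix $(\phi_\nu(F_\mu))_{\mu,\nu\in P}$ therefore has nonzero diagonal entries and at most $12^g$ nonzero entries in each row. Now apply Lemma \ref{lem:xue}.
\end{proof}

\subsection{Higher degrees and growth (Theorems \ref{thm:degrees} and \ref{thm:growth})}

Fix $n\in\{0,1\}$ and $0\le j\le g-2$, and set $k=g+n+2j$. Consider the linear map
\[\Phi:\Theta_{g+n}\to H^k(\Mod_{g,n}(\ell);\C),\qquad F\mapsto[\omega_F]\lambda_1^j.\]
It is equivariant for the deck group, since $\lambda_1$ is invariant. By Theorem \ref{thm:nonzero}, every element of its kernel vanishes on $J$. Proposition \ref{prop:count} and (\ref{eqn:size}) then show that $\Phi$ has rank at least $12^{-g}C_0\,\ell^{2g}$.

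Take $\mu=(1,\ldots,1)$, so that $\Phi(F_\mu)\ne0$. By (\ref{eqn:character}), the deck transformation $\tau_{11}\mapsto\tau_{11}+1$ multiplies this class by $e(1/\ell)\ne1$. So the deck group acts nontrivially on $H^k$, and (\ref{eqn:res}) is not surjective.

This proves both theorems for $n=0$, and for $n=1$ in the degrees $g+1,g+3,\ldots,3g-3$. For the remaining degrees, let $\pi:U_1\to U_0$ be the universal curve, and let $\psi$ be the first Chern class of its relative cotangent bundle. Integration over the fiber gives
\[\pi_*(\psi\cdot\pi^*a)=(2g-2)\,a.\]
Hence the equivariant maps $a\mapsto\pi^*a$ and $a\mapsto\psi\cdot\pi^*a$ are injective. Applied to the classes for $n=0$, they give both theorems for $n=1$ in the degrees $g,g+2,\ldots,3g-2$. \qed

\subsection{The stable range (Theorem \ref{thm:sharp})}

Now let $n$ and $b$ be arbitrary. The group $\Mod_{g,n}^b(\ell)$ has a classifying space $V$ that is a smooth quasi-projective variety. It is a finite cover of the moduli stack of curves with $n+b$ marked points and nonzero tangent vectors at $b$ of them. Forgetting the markings gives a dominant morphism $V\to U_0$. Choose a smooth compactification $\overline V$ with normal crossings boundary that maps to the compactification $X$ of $U_0$.

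For $\mu=(1,\ldots,1)$, the $g$-form $\omega_{F_\mu}$ pulls back to a nonzero holomorphic form on $\overline V$. Nonzero logarithmic forms on $\overline V$ have nonzero classes in $H^*(V;\C)$, by Deligne \cite[Cor.\ 3.2.13]{hodge2}. A mapping class that lifts the translation $\tau_{11}\mapsto\tau_{11}+1$ multiplies this class by $e(1/\ell)$. So (\ref{eqn:res}) is not surjective for $k=g$.

The second sentence of Theorem \ref{thm:sharp} now follows from the next proposition, which is a direct consequence of known results.

\begin{prop}[Gaifullin, Borel]\label{prop:stable}
If $n+b\le1$ and $k\le g-2$, then (\ref{eqn:res}) is an isomorphism for every $\ell$.
\end{prop}

\begin{proof}
Let $\mathcal I<\Mod_{g,n}^b$ be the Torelli group. Consider the spectral sequence
\[E_2^{p,q}=H^p\big(\Gamma(\ell);H^q(\mathcal I;\Q)\big)\Longrightarrow H^{p+q}(\Mod_{g,n}^b(\ell);\Q).\]
Gaifullin \cite{gaifullin} proves that for $q\le g-2$, the space $H^q(\mathcal I;\Q)$ is a finite-dimensional algebraic representation of $\Sp_{2g}(\Z)$. For any such representation $W$, the restriction $H^p(\Sp_{2g}(\Z);W)\to H^p(\Gamma(\ell);W)$ is an isomorphism for $p\le g-1$. This is Borel's theorem \cite{borel}, with the range computed in \cite{tshishiku}.

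So the finite group $\Sp_{2g}(\Z/\ell\Z)$ acts trivially on $E_2^{p,q}$ for $p+q\le g-2$. By semisimplicity, it acts trivially on the abutment in these degrees.
\end{proof}

\begin{thebibliography}{CKS86}
\setlength{\itemsep}{0pt}

\bibitem[And83]{anderson}
G.~W. Anderson, \emph{Theta functions and holomorphic differential forms on compact quotients of bounded symmetric domains}, Duke Math. J. \textbf{50} (1983).

\bibitem[BBP24]{BBP}
T.~Brendle, N.~Broaddus, and A.~Putman, \emph{The high-dimensional cohomology of the moduli space of curves with level structures II: punctures and boundary}, Israel J. Math. \textbf{260} (2024).

\bibitem[Bor81]{borel}
A.~Borel, \emph{Stable real cohomology of arithmetic groups II}, in Manifolds and Lie groups, Progr. Math. \textbf{14}, Birkh\"auser, 1981.

\bibitem[CKS86]{CKS}
E.~Cattani, A.~Kaplan, and W.~Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. \textbf{123} (1986).

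\bibitem[Del71]{hodge2}
P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971).

\bibitem[Del74]{hodge3}
P.~Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES \textbf{44} (1974).

\bibitem[Del85]{gabber}
P.~Deligne, \emph{Le lemme de Gabber}, Ast\'erisque \textbf{127} (1985).

\bibitem[Fab99]{faber}
C.~Faber, \emph{A conjectural description of the tautological ring of the moduli space of curves}, in Moduli of curves and abelian varieties, Aspects Math. \textbf{E33}, Vieweg, 1999.

\bibitem[FP20]{FP}
N.~Fullarton and A.~Putman, \emph{The high-dimensional cohomology of the moduli space of curves with level structures}, J. Eur. Math. Soc. \textbf{22} (2020).

\bibitem[Fre75]{freitag}
E.~Freitag, \emph{Holomorphe Differentialformen zu Kongruenzgruppen der Siegelschen Modulgruppe}, Invent. Math. \textbf{30} (1975).

\bibitem[Gai26a]{gaifullin}
A.~A. Gaifullin, \emph{Finite generation, algebraicity, and representation stability for homology of Torelli groups}, arXiv:2606.13517.

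\bibitem[Gai26b]{gaifullin3}
A.~A. Gaifullin, \emph{Finite generation of the second homology group of the genus three Torelli group}, arXiv:2611.20353.

\bibitem[Hai95]{hain}
R.~Hain, \emph{Torelli groups and geometry of moduli spaces of curves}, in Current topics in complex algebraic geometry, MSRI Publ. \textbf{28}, 1995.

\bibitem[Kol87]{kollar}
J.~Koll\'ar, \emph{Subadditivity of the Kodaira dimension: fibers of general type}, in Algebraic geometry, Sendai 1985, Adv. Stud. Pure Math. \textbf{10}, 1987.

\bibitem[KS03]{KS}
S.~Keel and L.~Sadun, \emph{Oort's conjecture for $A_g\otimes\C$}, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem[Loo95]{looijenga}
E.~Looijenga, \emph{On the tautological ring of $\mathcal M_g$}, Invent. Math. \textbf{121} (1995).

\bibitem[McC01]{mccarthy}
J.~D. McCarthy, \emph{On the first cohomology group of cofinite subgroups in surface mapping class groups}, Topology \textbf{40} (2001).

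\bibitem[Men65]{mennicke}
J.~Mennicke, \emph{Zur Theorie der Siegelschen Modulgruppe}, Math. Ann. \textbf{159} (1965).

\bibitem[Mum77]{mumford}
D.~Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. \textbf{42} (1977).

\bibitem[Put12]{putman2}
A.~Putman, \emph{The second rational homology group of the moduli space of curves with level structures}, Adv. Math. \textbf{229} (2012).

\bibitem[Put22]{putman}
A.~Putman, \emph{The stable cohomology of the moduli space of curves with level structures}, arXiv:2209.06183.

\bibitem[ST22]{ST}
D.~Studenmund and B.~Tshishiku, \emph{Counting flat cycles in the homology of locally symmetric spaces}, arXiv preprint, 2022.

\bibitem[Tsh19]{tshishiku}
B.~Tshishiku, \emph{Borel's stable range for the cohomology of arithmetic groups}, J. Lie Theory \textbf{29} (2019).

\bibitem[Wei83]{weissauer}
R.~Weissauer, \emph{Vektorwertige Siegelsche Modulformen kleinen Gewichtes}, J. Reine Angew. Math. \textbf{343} (1983).

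\bibitem[Xue92]{xue}
X.~Xue, \emph{On the Betti numbers of a hyperbolic manifold}, Geom. Funct. Anal. \textbf{2} (1992).

\end{thebibliography}

\end{document}
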